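\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[tm]{Definition}
\newtheorem{fact}[tm]{Fact}
\newtheorem{rem}[tm]{Remark}

\newcommand{\OR}{\mathrm{OR}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\crit}{\mathrm{cr}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\es}{\mathbb{E}}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\her}{\mathcal{H}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\om}{\omega}

\title{Inheriting strong cardinals from $V$\\ without an iterability hypothesis}
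\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in $\ZFC$ that there is a definable proper class premouse $R$ whose measurable cardinals and strong cardinals are exactly those of $V$. The agreement is local: if $\lambda=\beth_\lambda$ has uncountable cofinality, then a cardinal is $\lambda$-strong in $R$ iff it is $\lambda$-strong in $V$. The witnesses in $R$ are restrictions of extenders of $V$, and the proper segments of $R$ are fully iterable.

We also show that Woodin, Shelah and superstrong cardinals can be inherited, given the existence of one appropriate countable mouse. Neither result assumes anything about iteration trees on $V$.
\end{abstract}

\section{Introduction}

Suppose that $\kappa$ is a strong cardinal. Must there be a canonical inner model in which $\kappa$ is strong, by virtue of extenders coming from $V$? The analogous question for measurable cardinals has a positive answer, by work of Kunen \cite{kunen} and Mitchell \cite{mitchell}. For strong cardinals the obvious candidate fails: $\kappa$ need not even be measurable in the output of a fully backgrounded construction \cite[\S6]{inheriting}.

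Below a Woodin cardinal the core model gives a positive answer. Beyond that, two results are known. If $V$ is itself an iterable premouse, Steel's local $K^c$-construction \cite{localKc} inherits the strong and Woodin cardinals, and also the $\lambda$-strong cardinals for limit cardinals $\lambda$. If $V$ is coarsely iterable, Schlutzenberg's ultra-stack construction \cite{inheriting} inherits the strong and Woodin cardinals; it is remarked there that local strength appears to be lost.

Here we remove the iterability hypothesis for strong cardinals, and we recover local strength. Working in $\ZFC$, we define a proper class premouse $R$, without parameters, such that:
\begin{enumerate}[label=(\alph*)]
\item $R$ and $V$ have the same measurable cardinals and the same strong cardinals;
\item they have the same $\lambda$-strong cardinals whenever $\lambda=\beth_\lambda$ and $\cof(\lambda)>\om$;
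\item these properties are witnessed in $R$ by restrictions of extenders of $V$;
\item every proper segment of $R$ is fully iterable.
\end{enumerate}
Large cardinal properties in a premouse are always understood as witnessed by its extender sequence. The theorem (\ref{tm:main} and \ref{cor:zfc}) also covers strength relative to definable predicates, so that if $\OR$ is Woodin in $V$ then it is Woodin in $R$. The exactness in (a) and (b), and the backgrounding in (c), are essential to the problem. Without them, one could simply iterate a small mouse until every uncountable cardinal was strong.

We do not build $R$ from below. We start with a mouse $W$ and iterate away those of its total extenders which $V$ does not support. If there is an inner model with a Woodin cardinal then $W$ is a certain countable active mouse, well below $M_1$, and otherwise $W$ is the core model. Iterability of $R$ is then inherited from $W$. Whether $V$ supports an extender is a local matter, so the iteration agrees with its image under $j:V\to N$ as far as $V$ and $N$ agree. We show in \S\ref{sec:analysis} that $j$ acts on the relevant iterate of $W$ as an iteration map. The first extender of that map is either long, in which case its initial segments are on the sequence of $R$, or it is an image of the active extender of $W$. In the second case the required strength is supplied by $W$ itself.

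The same analysis applies to Woodin, Shelah and superstrong cardinals, if $W$ is correspondingly larger (\ref{tm:Woodin}). Thus a single mouse suffices for their inheritance, however large $V$ is and whether or not $V$ is iterable. But this part is conditional, and we fall short of proving the whole of the theorem of \cite{inheriting} in $\ZFC$. The mouse we need for Woodin cardinals has a measurable Woodin cardinal, which is beyond the reach of the iterability proof in \cite{neeman}.

Iterating a mouse to fit the large cardinals of $V$ is an idea which goes back to \cite{kunen}. Friedman \cite{friedman} uses a definable class length iteration of a small mouse to capture the stable core. The closest antecedents of our argument are the theorems that the levels of a backgrounded construction are iterates of a given mouse \cite[Theorem 3.2]{maxcore}, \cite[\S6]{inheriting}. In the core model case we rely on theorems of Jensen--Steel \cite{JS} and Schindler \cite{iterates}, and on full normalization, due to Steel and Schlutzenberg \cite{fullnorm}.

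\subsection{Notation and terminology}

\subsubsection{General}\label{sss:general}
We work in $\ZFC$. A cardinal $\lambda$ is \textbf{suitable} iff $\lambda=\beth_\lambda$ and $\cof(\lambda)>\om$. An elementary $j:V\to N$ is \textbf{closed} iff it is the ultrapower map of a short extender and ${}^\om N\subseteq N$. We say $j$ is \textbf{$\lambda$-strong} iff $\crit(j)<\lambda\leq j(\crit(j))$ and $V_\lambda\subseteq N$.

Suppose $\lambda$ is suitable and $j$ is $\lambda$-strong, with critical point $\kappa$. Then there is a closed $\lambda$-strong $j'$ with $\lambda<j'(\kappa)$ and $j'(B)\cap\lambda=j(B)\cap\lambda$ for all $B\subseteq\kappa$. If $\lambda<j(\kappa)$, use the extender of length $\lambda+1$ derived from $j$. If $\lambda=j(\kappa)$, first follow $j$ with the ultrapower by the image of its own extender.

\subsubsection{Premice}
Premice have Mitchell--Steel indexing \cite{fsit,outline}. We allow superstrong extenders as in \cite{inheriting}, although they matter only in \ref{tm:Woodin}(b). We write $P|\alpha$ for the initial segment of $P$ of height $\alpha$, and $P||\alpha$ for its passive version. The sequence $\es_+^P$ includes the active extender of $P$, and $\es^P$ does not. For $F\in\es^P_+$, its index is $\lh(F)$, its natural length is $\nu(F)$, and $F_a$ is its component measure at $a$.

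Let $P$ be a premouse and $\mu<\lambda$, where $\lambda$ is a cardinal of $P$. Then in $P$:
\begin{enumerate}[label=--]
\item $\mu$ is \textbf{measurable} iff it is the critical point of a $P$-total $F\in\es^P$;
\item $\mu$ is \textbf{$\lambda$-strong} iff there is $F\in\es^P$ with $\crit(F)=\mu$ and $\nu(F)\geq\lambda$, and is \textbf{strong} iff this holds for all such $\lambda$;
\item $\mu$ is \textbf{$A$-strong} iff for all such $\lambda$ there is such an $F$ with $i_F(A\cap\mu)\cap\lambda=A\cap\lambda$;
\item $\mu$ is \textbf{superstrong} iff there is $F\in\es^P$ with $\crit(F)=\mu$ such that $\nu(F)=i_F(\mu)$ is a cardinal of $P$;
\item $\delta$ is \textbf{Woodin} iff for each $A\subseteq\delta$ in $P$, some cardinal is $A$-strong in $P|\delta$.
\end{enumerate}
These imply the usual first order properties. For results in the other direction see \cite{extmax}; we will not use them.

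\subsubsection{Iteration trees}
\emph{Normal} means $0$-maximal. We write $M^\Uu_\alpha$, $E^\Uu_\alpha$, $i^\Uu_{\alpha\beta}$ for the models, extenders and embeddings of $\Uu$, and $M(\Uu)$, $\delta(\Uu)$ for the common part model and its height. If $\Uu$ has a last model then it is $M^\Uu_\infty$, and $b^\Uu$, $i^\Uu$ are the main branch and its embedding. A premouse is \textbf{fully iterable} iff it is iterable for stacks of normal trees of length ${<\Omega}$, for every regular $\Omega$.

\section{Fine structural preliminaries}

The first fact is standard; see \cite{fsit,outline}.\footnote{With superstrong extenders there is an exception to (1), when such an extender is applied to an active type 2 model. This will not arise: each of our trees either lies below a superstrong, or has no drops and is on a type 1 premouse.}

\begin{fact}\label{fact:trees}
Let $\Uu$ be a normal tree.
\begin{enumerate}[label=(\arabic*)]
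\item If $\alpha<\beta$ then $M^\Uu_\alpha$ and $M^\Uu_\beta$ agree strictly below $\lh(E^\Uu_\alpha)$, which is a cardinal of $M^\Uu_\beta$.
\item Distinct extenders $G,H$ used in $\Uu$ are incompatible. That is, they do not measure the same sets and agree on $\min(\nu(G),\nu(H))$.
\item Two normal trees via the same strategy, whose last models agree strictly below $\lambda$, use the same extenders of length ${<\lambda}$. So they coincide through the first node at which no such extender is used.
\item Let $F\in\es_+^P$ and let $\theta$ be a cardinal of $P||\lh(F)$ with $\crit(F)<\theta<\nu(F)$. Then the trivial completion of $F\rest\theta$ is on $\es^P$. It has natural length $\theta$ and index ${<\lh(F)}$, and the level it indexes projects to ${\leq\theta}$. We denote it simply by $F\rest\theta$.
\end{enumerate}
\end{fact}

\begin{dfn}
Let $Q$ be an active type 1 premouse, and $\mu_Q$ the critical point of its active extender. Then $Q$ \textbf{concentrates on} a formula $\psi$ iff
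\[\{\mu<\mu_Q \mid Q|\mu_Q\models\psi(\mu)\}\]
is in the normal measure of that extender. We say $Q$ is \textbf{reflecting} iff for each formula $\varphi$, it concentrates on the statement ``for all $p$ of rank ${<\mu}$, $\mu$ is $\{\xi\mid\varphi(\xi,p)\}$-strong''.

A \textbf{sharp} is a reflecting, $(0,\OR)$-iterable premouse $Q$ which is the $\Sigma_1$-hull in $Q$ of $\emptyset$.
\end{dfn}

A sharp $Q$ is sound and projects to $\om$. So any two sharps are lined up, and $Q$ has a unique $(0,\OR)$-strategy $\Sigma_Q$. By uniqueness, every hull of a tree via $\Sigma_Q$ is via $\Sigma_Q$; see \cite{stacks}.

\begin{lem}\label{lem:strategy}
Let $Q$ be a sharp and $j:V\to N$ be closed. Then $j(\Sigma_Q)\subseteq\Sigma_Q$.
\end{lem}
\begin{proof}
We have $j(Q)=Q$, and the two strategies agree on countable trees. Let $\Uu\in N$ have limit length and be via both. Let $b=j(\Sigma_Q)(\Uu)$ and $c=\Sigma_Q(\Uu)$, and let $(\bar\Uu,\bar b,\bar c)$ be the collapse of $(\Uu,b,c)$ in a countable elementary substructure. Then $\bar\Uu^\frown\bar c$ is via $\Sigma_Q$. The maps which exhibit $\bar\Uu^\frown\bar b$ as a hull of $\Uu^\frown b$ belong to $N$, by closure. So $\bar\Uu^\frown\bar b$ is via $j(\Sigma_Q)$, and hence via $\Sigma_Q$. Therefore $\bar b=\bar c$ and $b=c$.
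\end{proof}

The next lemma is of a familiar kind.

\begin{lem}\label{lem:dichotomy}
If there is a proper class inner model with a Woodin cardinal then there is a sharp.
\end{lem}
\begin{proof}
We first note that if $\delta$ is Woodin in a premouse $P$, then $P|\delta$ has a reflecting proper segment. Let $\Theta\subseteq\delta$ code the satisfaction relation of $P|\delta$, let $D$ be the set of $\Theta$-strong cardinals of $P|\delta$, and let $\mu$ be $(\Theta\oplus D)$-strong there. Then $\mu\in D$ and $P|\mu\prec P|\delta$. So the normal measure of a witnessing extender contains $D\cap\mu$. This measure is on the sequence by \ref{fact:trees}(4), and the level it indexes is reflecting.

Work in the given inner model. The $1$-small construction of \cite[\S\S11--12]{fsit} yields a premouse with a Woodin cardinal. Let $Q$ be the collapsed $\Sigma_1$-hull of $\emptyset$ in its least reflecting segment. Then $Q$ is reflecting, and no iterate of $Q$ has a reflecting proper segment.

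So if $\Uu$ is a limit length normal tree on $Q$, its Q-structure is an initial segment of $\mathcal J_\om(M(\Uu))$. By the branch uniqueness theorem \cite[\S6.2]{outline}, at most one cofinal branch has this Q-structure in its wellfounded part, and every cofinal wellfounded branch has it. Thus the iterability theorem of \cite[\S12]{fsit} shows that $Q$ is $(0,\om_1)$-iterable in the inner model. Moreover, this statement is $\Pi^1_2$, since the Q-structure is hyperarithmetic in a code for $\Uu$. By Shoenfield absoluteness it holds in $V$ and in all set generic extensions of $V$. For an uncountable tree, the unique branch found after collapsing the tree lies in $V$, by homogeneity. So $Q$ is $(0,\OR)$-iterable.
\end{proof}

If there is no sharp we use the core model. We need the following results about it.

\begin{fact}\label{fact:K}
Suppose there is no proper class inner model with a Woodin cardinal.
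\begin{enumerate}[label=(\arabic*)]
\item (Jensen--Steel \cite{JS}.) The core model $K$ is a definable proper class premouse. It has a unique strategy $\Sigma_K$ for set-sized trees, and $\Sigma_K$ is definable.
\item (Schindler \cite{iterates}; see \cite{tall} for the setting of \cite{JS}.) If $j:V\to N$ is closed, then there is a normal tree $\Ss$ on $K$, of length at most $\OR+1$, with last model $j(K)$ and with $i^\Ss=j\rest K$.
\item (Local definability; \cite[\S6]{cmip}, \cite[Lemma 3.5]{GSS}.) If also $\lambda$ is suitable and $V_\lambda\subseteq N$, then $K|\lambda=j(K)|\lambda$.
\end{enumerate}
\end{fact}

\begin{dfn}
A \textbf{source} is a premouse $W$ such that either $W$ is a sharp, or there is no proper class inner model with a Woodin cardinal and $W=K$. The \textbf{canonical source} is the least sharp if there is one, and is $K$ otherwise.
\end{dfn}

By \ref{lem:dichotomy} the canonical source exists, and it is definable without parameters. The strategy of a source is unique, so it has the condensation required for full normalization. This gives:

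\begin{fact}[{\cite[Theorem 1.1]{fullnorm}}]\label{fact:norm}
Let $W$ be a source. Then $\Sigma_W$ extends to a strategy for stacks of normal trees. If a set-sized stack via this strategy has a last model and does not drop on its main branch, then there is a normal tree via $\Sigma_W$, not dropping on its main branch, with the same last model and the same iteration map.
\end{fact}

\section{The local iteration}

\begin{dfn}
Let $F$ be on the sequence of some premouse, with $\mu=\crit(F)$ and $\nu=\nu(F)$. Then $F$ is \textbf{certified} iff there is a short extender $G$ over $V$, with critical point $\mu$ and wellfounded ultrapower, such that
\[F_a\subseteq G_a\text{ for all }a\in[\nu]^{<\om},\qquad\text{and}\qquad \her_{|\nu|}\subseteq\Ult(V,G).\]
\end{dfn}

\begin{lem}\label{lem:absolute}
Let $j:V\to N$ be closed, let $\lambda$ be suitable and $V_\lambda\subseteq N$. Let $F\in N$ be on the sequence of a premouse.
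\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\nu(F)\leq\lambda$ and $F$ is certified in $N$, then $F$ is certified.
\item If $\nu(F)<\lambda$ and $F$ is certified, then $F$ is certified in $N$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu=\crit(F)$ and $\nu=\nu(F)$. Then $V_{\mu+1}\cup\her_{|\nu|}\subseteq N$. So an extender $G\in N$ with critical point $\mu$ is over $N$ iff it is over $V$, and the two ultrapowers agree below rank $i_G(\mu)$. As ${}^\om N\subseteq N$, the two models agree on whether $G$ is countably complete, and hence on whether its ultrapower is wellfounded. This gives (a). For (b), a certificate for $F$ remains one when cut down to length at most $(2^{|\nu|})^+$, and it then belongs to $V_\lambda$.
\end{proof}

\begin{dfn}
An extender $F\in\es^P_+$ is \textbf{relevant} in $P$ iff $\nu(F)$ is a cardinal of $P$, and either $F$ is type 1 or $\nu(F)$ is a limit cardinal of $P$.

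Let $W$ be a source. The \textbf{local iteration} of $W$ is the following tree $\Tt$, with models $M_\alpha$, extenders $E_\alpha$ and maps $i_{\alpha\beta}$. We use the rules for normal trees, and follow $\Sigma_W$ at limits. We take $E_\alpha$ to be the shortest extender relevant in $M_\alpha$ which is either uncertified or is the active extender of $M_\alpha$.

If there is no such extender, $\Tt$ stops and we set $R(W)=M_\alpha$. If $\Tt$ never stops, we set $R(W)=\bigcup_{\alpha\in\OR}M_\alpha||\lh(E_\alpha)$.
\end{dfn}

A relevant extender is total, and its natural length is the largest cardinal of the level it indexes. For the rest of the paper we fix a source $W$, with local iteration $\Tt$, and write $R=R(W)$.

\begin{lem}\label{lem:basic}
The tree $\Tt$ is normal and has no drops. Moreover, $R$ is a proper class premouse, its proper segments are fully iterable, and every extender relevant in $R$ is certified.
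\end{lem}
\begin{proof}
Suppose $\Tt\rest(\beta+1)$ is normal and has no drops, and let $\alpha<\beta$. Since $\nu(E_\alpha)$ is a cardinal of $M_\alpha$ and $\lh(E_\alpha)$ is a cardinal of $M_\beta$, the two models have the same cardinals below $\lh(E_\alpha)$. So they have the same relevant extenders of length ${<\lh(E_\alpha)}$. These are all certified, by the choice of $E_\alpha$. Hence $\lh(E_\beta)>\lh(E_\alpha)$, if $E_\beta$ exists.

If $E_\beta$ is to be applied to $M_\alpha$ and $\mu=\crit(E_\beta)$, then $\mu<\nu(E_\alpha)$. So
\[\pow(\mu)\cap M_\alpha=\pow(\mu)\cap (M_\alpha||\lh(E_\alpha))=\pow(\mu)\cap M_\beta.\]
As $E_\beta$ is total over $M_\beta$, there is no drop.

If $W$ is a sharp then the active extender of $M_\alpha$ is always relevant, so $\Tt$ never stops. Thus $R$ is a proper class in all cases. The argument of the first paragraph, with $R$ in place of $M_\beta$, shows that its relevant extenders are certified. Each proper segment of $R$ is a proper segment of some $M_\alpha$, and so is fully iterable by \ref{fact:norm}.
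\end{proof}

\begin{lem}[Coherence]\label{lem:coherence}
Let $j:V\to N$ be closed, let $\lambda$ be suitable and $V_\lambda\subseteq N$. Then $R|\lambda=j(R)|\lambda$.
\end{lem}
\begin{proof}
Let $\Tt'=j(\Tt)$, with models $M'_\alpha$ and extenders $E'_\alpha$. This is the local iteration of $j(W)$ as computed in $N$. We prove by induction on $\alpha$ that if $\lh(E_\beta)<\lambda$ for all $\beta<\alpha$, then:
\begin{enumerate}[label=--]
\item $\Tt\rest(\alpha+1)$ and $\Tt'\rest(\alpha+1)$ have the same extenders and tree order;
\item $M_\alpha=M'_\alpha$ if $W$ is a sharp, and $M_\alpha|\lambda=M'_\alpha|\lambda$ if $W=K$.
\end{enumerate}
For $\alpha=0$ this holds because $W$ is countable, or by \ref{fact:K}(3).

Suppose it holds at $\alpha$. As $\lambda$ is a cardinal, $M_\alpha$ and $M'_\alpha$ have the same relevant extenders of length ${<\lambda}$. By \ref{lem:absolute}, $V$ and $N$ agree on which of them are certified. So if either tree uses an extender of length ${<\lambda}$ at stage $\alpha$, then $E_\alpha=E'_\alpha$. The statement then holds at $\alpha+1$, because the part below $\lambda$ of an ultrapower by $E_\alpha$ depends only on the part below $\lambda$ of the original model.

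Let $\alpha$ be a limit, and let $b,b'$ be the branches chosen there by $\Tt,\Tt'$. It suffices to see that $b=b'$. If $W$ is a sharp, use \ref{lem:strategy}. Suppose $W=K$, and let $\delta=\delta(\Tt\rest\alpha)$. If $\delta=\lambda$ then $\cof(\alpha)>\om$, so the clubs $b,b'$ meet cofinally and are equal. If $\delta<\lambda$, then $M'_\alpha|\lambda$ lies in the wellfounded part of the direct limit of $\Tt\rest\alpha$ along $b'$. So the direct limits along $b$ and $b'$ both contain every subset of $\delta$ in $L[M(\Tt\rest\alpha)]$. If $b\neq b'$, the branch uniqueness theorem makes $\delta$ Woodin in that model, a contradiction.

Finally, at the first $\alpha$ where $\Tt$ uses no extender of length ${<\lambda}$, neither does $\Tt'$. So $R|\lambda=M_\alpha|\lambda=M'_\alpha|\lambda=j(R)|\lambda$.
\end{proof}

\section{Analysis of closed embeddings}\label{sec:analysis}

Throughout this section fix a closed $j:V\to N$, with critical point $\kappa$. Let $\alpha$ be the first stage at which $\Tt$ uses no extender of length ${<\kappa}$. Let $\Tt_0=\Tt\rest(\alpha+1)$ and $P=M_\alpha$. Then $P|\kappa=R|\kappa$. Note that $\kappa^{+P}<\OR^P$, since $P$ is either a proper class or an active type 1 premouse of height ${>\kappa}$.

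\begin{lem}\label{lem:normal_form}
There are a normal tree $\Xx$ on $W$ via $\Sigma_W$, whose main branch does not drop, and an elementary $k:M^\Xx_\infty\to j(P)$, such that
\[k\rest(j(\kappa)+1)=\mathrm{id}\qquad\text{and}\qquad k\circ i^\Xx=j\circ i_{0\alpha}.\]
In particular, $M^\Xx_\infty|j(\kappa)=j(R)|j(\kappa)$. If $W$ is a sharp then $\alpha=\kappa$, and we can take $\Xx=j(\Tt_0)$ and $k=\mathrm{id}$.
\end{lem}
\begin{proof}
Let $\Uu=j(\Tt_0)$. This is a tree on $j(W)$ with last model $j(P)$, and $i^\Uu\circ j\rest W=j\circ i_{0\alpha}$.

Suppose $W$ is a sharp. Then $|M_\beta|<\kappa$ for $\beta<\kappa$, so $\alpha=\kappa$. Also $j\rest W=\mathrm{id}$, and $\Uu$ is via $\Sigma_W$ by \ref{lem:strategy}. So $\Xx=\Uu$ works.

Suppose $W=K$, and let $\Ss$ be as in \ref{fact:K}(2). Fix a strong limit cardinal $\eta>j(\kappa)$. Choose an ordinal $\beta$ on the main branch of $\Ss$ such that $\sigma=i^\Ss_{\beta\infty}$ is the identity on $\eta+1$. All extenders of $\Uu$ have length ${<j(\kappa)}$. So $\Uu$ is the copy under $\sigma$ of a tree $\bar\Uu$ on $M^\Ss_\beta$ which has the same extenders and tree order. Let $k:M^{\bar\Uu}_\infty\to j(P)$ be the copy map. Then $k\circ i^{\bar\Uu}=i^\Uu\circ\sigma$, and $k$ is the identity below $\eta$.

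The tree $\bar\Uu$ has no drops and its models are proper classes. As there is no inner model with a Woodin cardinal, each of its limit initial segments has just one cofinal wellfounded branch. So the stack $(\Ss\rest(\beta+1),\bar\Uu)$ is via the strategy of \ref{fact:norm}. Let $\Xx$ be its normalization. Then
\[k\circ i^\Xx=k\circ i^{\bar\Uu}\circ i^\Ss_{0\beta}=i^\Uu\circ j\rest K=j\circ i_{0\alpha}.\qedhere\]
\end{proof}

Fix $\Xx,k$ as in the lemma.

\begin{lem}\label{lem:factor}
$\Tt_0$ is a proper initial segment of $\Xx$, and $\alpha\in b^\Xx$, and $k\circ i^\Xx_{\alpha\infty}=j\rest P$.
\end{lem}
\begin{proof}
Since $M^\Xx_\infty|\kappa=P|\kappa$, the tree $\Xx$ extends $\Tt_0$, by \ref{fact:trees}(3). Let $\beta$ be the largest element of $b^\Xx\cap[0,\alpha]_\Tt$.

Every element of $M_\beta$ has the form $i_{0\beta}(f)(a)$, where $f\in W$ and $a$ is a finite set of generators of extenders used along $[0,\beta]_\Tt$. These generators are below $\kappa$, and they are fixed by $i_{\beta\alpha}$ and by $i^\Xx_{\beta\infty}$. So by \ref{lem:normal_form},
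\begin{equation}\label{eqn:commute}
k\circ i^\Xx_{\beta\infty}=j\circ i_{\beta\alpha}.
\end{equation}
The right side has a critical point $\mu\leq\kappa$. So $\beta$ is not the last node of $\Xx$, and the extender $H$ applied to $M_\beta$ along $b^\Xx$ has critical point $\mu$.

Suppose $\beta<\alpha$, and let $G$ be the extender applied to $M_\beta$ along $[0,\alpha]_\Tt$. Then $\crit(G)=\mu$ and $\nu(G)<\kappa$. For finite $a\subseteq\min(\nu(G),\nu(H))$ and $A\subseteq[\mu]^{|a|}$ in $M_\beta$, line (\ref{eqn:commute}) gives
\[A\in G_a\iff a\in j(i_{\beta\alpha}(A))\iff a\in k(i^\Xx_{\beta\infty}(A))\iff A\in H_a.\]
But $G$ and $H$ are used at different stages of $\Xx$, by the choice of $\beta$. This contradicts \ref{fact:trees}(2). So $\beta=\alpha$.
\end{proof}

\begin{dfn}
The \textbf{leading extender} of $j$ is the extender $F=E^\Xx_\xi$ which is applied to $P$ along $b^\Xx$. We say that $j$ has \textbf{top type} iff $F$ is the active extender of $M^\Xx_\xi$ and $W$ is a sharp.
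\end{dfn}

Fix this $F$ and $\xi$. By \ref{lem:factor}, $\crit(F)=\kappa$, the extender $F$ measures exactly the subsets of $\kappa$ in $P$, and $\nu(F)\leq j(\kappa)$. Moreover,
\begin{equation}\label{eqn:derived}
A\in F_a\iff a\in j(A),\qquad\text{for }a\in[\nu(F)]^{<\om}\text{ and }A\in\pow([\kappa]^{|a|})\cap P.
\end{equation}
Consequently, if $\her_{|\nu(F)|}\subseteq N$ then $F$ is certified, by the extender of $j$.

\begin{lem}\label{lem:top}
If $j$ has top type and $W$ concentrates on $\psi$, then $j(R)|j(\kappa)\models\psi(\kappa)$.
\end{lem}
\begin{proof}
There are no drops in $\Xx$, so $M^\Xx_\xi$ also concentrates on $\psi$. We have $M^\Xx_\xi|\kappa=R|\kappa$. So $\{\mu<\kappa\mid R|\kappa\models\psi(\mu)\}$ is in the normal measure of $F$. Now apply line (\ref{eqn:derived}).
\end{proof}

We now come to the main lemma. Part (b) extends coherence a little past $\lambda$, which is what lets us inherit the exact degree of strength.

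\begin{lem}\label{lem:main}
Let $\lambda$ be suitable, with $\kappa<\lambda<j(\kappa)$ and $V_\lambda\subseteq N$. Let $\lambda^*=\lambda^{+j(R)}$. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\lh(F)<\lambda$ then $j$ has top type.
\item $R||\lambda^*=j(R)||\lambda^*$.
\item If $\lh(F)\geq\lambda$, then there is $F'\in\es^R$ with $\crit(F')=\kappa$ and $\nu(F')=\lambda$ such that $F'\rest\lambda$ is derived from $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\gamma$ be the first stage at which $\Tt$ uses no extender of length ${<\lambda}$. By \ref{lem:coherence} and \ref{lem:normal_form},
\[M_\gamma|\lambda=R|\lambda=j(R)|\lambda=M^\Xx_\infty|\lambda.\]
So $\Xx\rest(\gamma+1)=\Tt\rest(\gamma+1)$, by \ref{fact:trees}(3).

Part (a): If $\lh(F)<\lambda$ then $\xi<\gamma$, so $F$ is the extender $E_\xi$ of $\Tt$. But $F$ is certified, since $V_\lambda\subseteq N$. By the definition of $\Tt$, then, $F$ is the active extender of $M_\xi$. In particular $W\neq K$.

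Part (b): We have $\lambda^*<j(\kappa)$, so $\lambda^*$ is also the successor of $\lambda$ in $M^\Xx_\infty$. If $E^\Xx_\gamma$ exists then its length is a cardinal of $M^\Xx_\infty$ above $\lambda$, and so $\lh(E^\Xx_\gamma)\geq\lambda^*$. In any case it follows that
\[M_\gamma||\lambda^*=M^\Xx_\infty||\lambda^*=j(R)||\lambda^*.\]
Let $G$ be relevant in $M_\gamma$ with $\lh(G)<\lambda^*$. Then $G$ is not the active extender of $M_\gamma$, and $\nu(G)\leq\lambda$. The models $M_\gamma$ and $j(R)$ have the same cardinals ${\leq\lambda}$, so $G$ is relevant in $j(R)$. By \ref{lem:basic} applied in $N$, it is certified in $N$. By \ref{lem:absolute}(a), it is certified. Hence if $E_\gamma$ exists then $\lh(E_\gamma)\geq\lambda^*$, and so $R||\lambda^*=M_\gamma||\lambda^*$.

Part (c): Here $\xi\geq\gamma$, and $\nu(F)\geq\lambda$ because $\lambda$ is a cardinal.

Suppose $\nu(F)>\lambda$, and let $F'=F\rest\lambda$. By \ref{fact:trees}(4) and (1), $F'$ is on the sequence of $M^\Xx_\infty$, and its index is below $\lambda^*$. So $F'\in\es^R$ by (b).

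Suppose $\nu(F)=\lambda$. Then $\lh(F)$ is the successor of $\lambda$ in $M^\Xx_\infty$, that is, $\lh(F)=\lambda^*$. As $\lh(E^\Xx_\gamma)\geq\lambda^*$, we get $\xi=\gamma$. So $F$ is on the sequence of $M_\gamma$, at index $\lambda^*$. It is certified, since $\her_\lambda\subseteq N$. It is not the active extender of $M_\gamma$, since it is not type 1. So if $E_\gamma$ exists then $\lh(E_\gamma)>\lambda^*$. Therefore $F\in\es^R$, and we take $F'=F$.

In both cases $F'\rest\lambda$ is derived from $j$, by line (\ref{eqn:derived}).
\end{proof}

\section{A premouse inheriting large cardinals}

We can now state the main theorem.

\begin{tm}\label{tm:main}
Let $W$ be a source and $R=R(W)$. Then $R$ is a proper class premouse whose proper segments are fully iterable, and all extenders relevant in $R$ are certified. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\kappa$ is measurable in $R$ iff $\kappa$ is measurable.
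\item Let $\kappa<\lambda$, with $\lambda$ suitable. Let $B\subseteq\kappa$ be definable from parameters over $R|\kappa$, and let $A\subseteq\lambda$. Then the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item there is a $\lambda$-strong $j:V\to N$ with $\crit(j)=\kappa$ and $j(B)\cap\lambda=A$;
\item there is $G\in\es^R$ with $\crit(G)=\kappa$ and $\nu(G)=\lambda$ and $i_G(B)\cap\lambda=A$.
\end{enumerate}
\item For suitable $\lambda>\kappa$, $\kappa$ is $\lambda$-strong in $R$ iff $\kappa$ is $\lambda$-strong. Hence $\kappa$ is strong in $R$ iff $\kappa$ is strong.
\end{enumerate}
\end{tm}
\begin{proof}
The first statement is \ref{lem:basic}.

Part (a): Suppose $\kappa$ is measurable in $R$. By \ref{fact:trees}(4), $R$ has a total type 1 extender with critical point $\kappa$. This is relevant, so it is certified, and $\kappa$ is measurable.

Conversely, suppose $\kappa$ is measurable. Let $j:V\to N$ be the ultrapower by a normal measure on $\kappa$ of Mitchell order $0$, and adopt the notation of \S\ref{sec:analysis}. Since $\kappa$ is not measurable in $N$, the previous paragraph applied in $N$ shows:
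\begin{equation}\label{eqn:not_meas}
\kappa\text{ is not measurable in }j(R).
\end{equation}

\begin{clm}
$F$ is type 1 and $F\in\es^P$.
\end{clm}
\begin{proof}
If $F$ were not type 1, then $F\rest\kappa^{+P}$ would be a total extender on the sequence of $M^\Xx_\infty$, by \ref{fact:trees}(4). Its index would be below $j(\kappa)$, contradicting line (\ref{eqn:not_meas}).

So $M^\Xx_\xi||\lh(F)$ has largest cardinal $\kappa^{+P}$. Suppose $\xi>\alpha$. Then $\lh(E^\Xx_\alpha)$ is a cardinal of that structure above $\kappa$, so it equals $\kappa^{+P}$. This is impossible, as a cardinal of $P$ does not index an extender on $\es^P_+$. Thus $\xi=\alpha$.

Finally, $F$ is not the active extender of $P$. Otherwise $j$ has top type, and since $W$ is reflecting, \ref{lem:top} makes $\kappa$ strong in $j(R)|j(\kappa)$. This again contradicts line (\ref{eqn:not_meas}).
\end{proof}

The extender $F$ is certified, since $\her_{\kappa^+}\subseteq N$. Let $G$ be relevant in $P$ with $\lh(G)<\lh(F)$. We have $P||\lh(F)=j(R)||\lh(F)$, and the two models have the same cardinals ${\leq\kappa^{+P}}$. So $G$ is relevant in $j(R)$, and hence certified in $N$. If $\nu(G)=\kappa^{+P}$ then $G$ is type 1 with critical point $\kappa$, contradicting line (\ref{eqn:not_meas}). So $\nu(G)\leq\kappa$, and $G$ is certified by \ref{lem:absolute}(a), applied with $\lambda=\kappa$.

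Therefore $\Tt$ uses no extender of length ${\leq\lh(F)}$ at stage $\alpha$. So $F$ is on $\es^R$ and is total over $R$.

Part (b): Assume (ii). The extender $G$ is relevant in $R$, and the ultrapower map of a certificate for $G$ witnesses (i).

Assume (i). By \S\ref{sss:general} we may take $j$ closed, with $\lambda<j(\kappa)$. Let $F$ be its leading extender. If $\lh(F)\geq\lambda$ then \ref{lem:main}(c) gives (ii). Otherwise $j$ has top type, by \ref{lem:main}(a). Say $B$ is defined over $R|\kappa$ by $\varphi$ from $p$. Then $j(B)$ is defined over $j(R)|j(\kappa)$ by $\varphi$ from $p$, and $j(B)\cap\kappa=B$. Since $W$ is reflecting, \ref{lem:top} shows that $\kappa$ is $j(B)$-strong in $j(R)|j(\kappa)$. Using \ref{fact:trees}(4), we get $G\in\es^{j(R)}$ with $\crit(G)=\kappa$, $\nu(G)=\lambda$ and
\[i_G(B)\cap\lambda=j(B)\cap\lambda=A.\]
As $\lh(G)<\lambda^{+j(R)}$, we have $G\in\es^R$ by \ref{lem:main}(b).

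Part (c): Apply (b) with $B=A=\emptyset$, together with \ref{fact:trees}(4).
\end{proof}

Taking $W$ to be the canonical source, we obtain:

\begin{cor}[$\ZFC$]\label{cor:zfc}
There is a proper class premouse $R$, definable without parameters, which satisfies the conclusions of \ref{tm:main} and \ref{lem:coherence}.
\end{cor}

Recall that ``$\OR$ is Woodin'' is the scheme which asserts, for each definable class $A$, that there is an $A$-strong cardinal.

\begin{cor}
If $\OR$ is Woodin in $V$, then $\OR$ is Woodin in the model $R$ of \ref{cor:zfc}.
\end{cor}
\begin{proof}
Let $A$ be defined over $R$ by $\varphi$ from $p$. Let $C$ be a definable club class of ordinals $\beta$ such that $p\in R|\beta$ and $\varphi$ is absolute between $R|\beta$ and $R$. Let $\kappa$ be $(A\oplus C)$-strong in $V$. Then $C\cap\kappa$ is unbounded in $\kappa$, so $\kappa\in C$, and $A\cap\kappa$ is definable over $R|\kappa$. By \ref{tm:main}(b), $\kappa$ is $A$-strong in $R$.
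\end{proof}

Theorem \ref{tm:main} holds for every sharp. By using a larger one, we can add further conclusions to it.

\begin{tm}\label{tm:Woodin}
Let $Q$ be a sharp and $R=R(Q)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mu_Q$ is Woodin in $Q$, then every Woodin cardinal is Woodin in $R$.
\item If $Q$ concentrates on ``$\mu$ is superstrong'', then every Shelah cardinal, and so every superstrong cardinal, is superstrong in $R$.
\end{enumerate}
\end{tm}
\begin{proof}
For inaccessible $\theta$ and $\beta<^\Tt\theta$, let $F^\theta_\beta$ be the extender applied to $M_\beta$ along $[0,\theta)_\Tt$. Its length is below $\theta$. Say that $g:\theta\to\theta$ is \textbf{fast} iff all its values are suitable and $g(\beta)>\lh(F^\theta_\beta)$ for every $\beta<^\Tt\theta$.

\begin{clm}
Let $g:\kappa\to\kappa$ be fast. Suppose there is $j:V\to N$ with $\crit(j)=\kappa$ and $V_{j(g)(\kappa)+1}\subseteq N$. Then there is a closed $j$ of top type, with critical point $\kappa$, such that $\lambda=j(g)(\kappa)$ is suitable and $V_\lambda\subseteq N$.
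\end{clm}
\begin{proof}
The ordinal $\lambda=j(g)(\kappa)$ is suitable in $N$, hence in $V$, and $\kappa<\lambda<j(\kappa)$. Replace $j$ with the ultrapower by its extender of length $\lambda+1$. This is closed, its target contains $V_\lambda$, and it gives the same value for $j(g)(\kappa)$. By \ref{lem:normal_form} and \ref{lem:factor}, the leading extender $F$ is the term at index $\kappa$ of $j(\langle F^\kappa_\beta\rangle_{\beta<^\Tt\kappa})$. So $\lh(F)<\lambda$, and $j$ has top type by \ref{lem:main}(a).
\end{proof}

Part (a): Let $\delta$ be Woodin. By the usual reflection argument from the comparison lemma, there is a club $C\subseteq[0,\delta)_\Tt$ such that $i_{\beta\delta}(\beta)=\delta$ for all $\beta\in C$. Let $g:\delta\to\delta$ be fast, with $g(\beta)>\min(C\setminus(\beta+1))$ for all $\beta$. Since $\delta$ is Woodin, there is $\kappa<\delta$ closed under $g$ which is the critical point of some $j:V\to N$ with $V_{j(g)(\kappa)+1}\subseteq N$. Then $\kappa\in C$, so $g\rest\kappa$ is fast.

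By the claim we may take $j$ to have top type. So $\kappa$ is the critical point of the active extender of the iterate $M^\Xx_\xi$ of $Q$, and hence $\kappa$ is Woodin in $M^\Xx_\xi$. This model agrees with $M_\kappa$ below $\kappa$ and has the same subsets of $\kappa$. So $\kappa$ is Woodin in $M_\kappa$, and $\delta=i_{\kappa\delta}(\kappa)$ is Woodin in $M_\delta$. Finally, $R|\delta=M_\delta|\delta$ and $\pow(\delta)\cap R\subseteq M_\delta$. So $\delta$ is Woodin in $R$.

Part (b): Let $\kappa$ be Shelah. Choose a fast $g:\kappa\to\kappa$ such that whenever $\beta$ is superstrong in $R|\kappa$, this is witnessed by an extender of length ${<g(\beta)}$. Let $j,\lambda$ be given by the claim. By \ref{lem:top}, $\kappa$ is superstrong in $j(R)|j(\kappa)$. By the choice of $g$, there is a witness of length ${<\lambda}$. Since $R|\lambda=j(R)|\lambda$ and $\lambda$ is a cardinal, it is also a witness in $R$.
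\end{proof}

\begin{rem}
The proof of (a) shows why Woodin cardinals are harder for this method than strong ones. Below a Woodin cardinal, some embedding has top type for every choice of the countable source $Q$. So it is $\mu_Q$, a measurable cardinal, whose properties are transferred to the Woodin cardinals of $V$. For strong cardinals it sufficed that $Q$ be reflecting, and in the absence of such a mouse the core model is available.
\end{rem}

\section{Questions}

The results leave the following open.
\begin{enumerate}[label=--]
\item Does $\ZFC$ prove that there is a definable premouse satisfying the conclusions of \ref{tm:main} in which every Woodin cardinal is Woodin? By \ref{tm:Woodin}, it remains to handle universes with a Woodin cardinal but no sharp $Q$ in which $\mu_Q$ is Woodin. If such a universe is coarsely iterable, then \cite{inheriting} gives the inheritance of strong and Woodin cardinals, but not of local strength.
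\item Does \ref{tm:main}(c) hold when $\lambda=\beth_\lambda$ has cofinality $\om$? We used closure under $\om$-sequences in \ref{lem:absolute} and \ref{fact:K}(2).
\end{enumerate}

\end{document}
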